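\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}[theorem]{Question}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\cK}{\mathcal K}
\newcommand{\cA}{\mathcal A}
\newcommand{\cS}{\mathcal S}
\newcommand{\cI}{\mathcal I}
\newcommand{\fM}{\mathfrak M}
\newcommand{\fS}{\mathfrak S}
\newcommand{\fJ}{\mathfrak J}
\newcommand{\ep}{\epsilon}
\newcommand{\br}[1]{\langle #1\rangle}

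\begin{document}
\title[Additive forms of odd degree]{A sharp bound for systems of additive forms of odd degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that any $R$ additive equations of odd degree $k$ in more than $(1+o(1))Rk\log_2k$ variables have a non-zero integer solution, uniformly in $R$, and likewise for inequalities with real coefficients. The constant is best possible. For arbitrary odd degrees $\le k$ we show that $O(Rk^3)$ variables suffice.
\end{abstract}

\maketitle

\section{Introduction}
This paper concerns the number of variables which forces a system of additive forms of odd degree to have an integer zero. No condition of non-singularity or local solubility is imposed. We first construct measures on $\Z_p$ for which all the relevant exponential sums are non-negative (Theorem \ref{tool}), and deduce that the $p$-adic densities of a large class of systems are positive (Theorem \ref{local}). We then pass to integer solutions by the circle method.

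\subsection{Basic definitions}
Throughout, $k\ge3$ is odd and $\cK$ is a set of odd positive integers with largest element $k$. We write $|\cdot|$ for the maximum norm, $\log$ for the natural logarithm, and $e(t)=e^{2\pi it}$.

\begin{definition}
An \emph{additive system} in $s$ variables over a field $K$, with degrees in $\cK$, is a collection $F=(F_d)_{d\in\cK}$ where
\[
F_d(x)=\sum_{j=1}^s a_{dj}x_j^d,\qquad a_{dj}\in K^{R_d},\quad R_d\ge0 .
\]
It consists of $R:=\sum_dR_d$ forms and has total degree $D:=\sum_d dR_d$. If $\cK=\{k\}$ we say that $F$ has \emph{degree} $k$. For $K=\R$ we put
\[
N_F(P,\ep):=\#\{x\in\Z^s: |x|\le P,\ |F(x)|<\ep\}.
\]
\end{definition}

If the coefficients are integers, then $N_F(P,1)$ counts integer zeros of $F$.

\begin{definition}\leavevmode
\begin{enumerate}
\item $v_K(R,k)$ is the largest $s$ for which some additive system of $R$ forms of degree $k$ over $K$ has no zero in $K^s\setminus\{0\}$.
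\item $w(R,k)$ is the largest $s$ for which some real additive system of $R$ forms of degree $k$ is bounded away from $0$ on $\Z^s\setminus\{0\}$.
\end{enumerate}
\end{definition}

By compactness, the $p$-adic systems without non-trivial zeros form an open set. If this set is non-empty, it therefore contains a rational system. Hence
\begin{equation}\label{chain}
v_{\Q_p}(R,k)\le v_\Q(R,k)\le w(R,k).
\end{equation}
The following example goes back to Chowla and Shimura \cite{CS}.

\begin{example}\label{lower}
Let $p\ge7$ be a prime with $p\equiv3\pmod 4$, let $k=(p-1)/2$, and put $l=\lfloor\log_2p\rfloor>\log_2k$. The $k$-th powers modulo $p$ are $0,\pm1$. So $G(y)=\sum_{j=0}^{l-1}2^jy_j^k$ is divisible by $p$ only if all $y_j$ are, and the valuation of $G(y)$ is a multiple of $k$ for every non-zero $y\in\Q_p^l$. It follows that the form $\sum_{i=0}^{k-1}p^iG(y^{(i)})$ in $kl$ variables has no non-trivial $p$-adic zero. Taking $R$ copies in disjoint sets of variables we get
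\[
v_{\Q_p}(R,k)>Rk\log_2k .
\]
\end{example}

\subsection{Earlier results and the basic question}
The finiteness of $v_\Q(R,k)$ and $w(R,k)$ is contained in the theorems of Birch \cite{Bi} and Schmidt \cite{Sc} on forms of odd degree. Davenport and Lewis \cite{DL} proved in 1969 that
\[
v_\Q(R,k)<9R^2k\log(3Rk).
\]
Systems of inequalities were treated by Nadesalingam and Pitman \cite{NP}.

The analytic side of the problem is now well understood. Under a rank condition, and assuming that there are non-singular local solutions, Br\"udern and Cook \cite{BC} need only $O(Rk\log k)$ variables. See Freeman \cite{Fr} for real coefficients, and Rome and Yamagishi \cite{RY} for a recent refinement.

The difficulty lies at the primes which are small in terms of $R$ and $k$. For a single form, Tiet\"av\"ainen \cite{Ti} showed that Example \ref{lower} is asymptotically extremal, that is, $v_{\Q_p}(1,k)\le(1+o(1))k\log_2k$ uniformly in $p$. For systems, Low, Pitman and Wolff \cite{LPW} bounded $v_{\Q_p}(R,k)$ by $O(R^2k\log k)$ for large odd $k$, and by $O(Rk^3\log(Rk))$ in general. Knapp \cite{Kn} obtained $O(R^2k^2)$. None of these bounds is linear in $R$.

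\begin{question}\label{question}
Does $v_\Q(R,k)$ grow linearly in $R$? More precisely, is Example \ref{lower} asymptotically extremal for every $R$?
\end{question}

\subsection{Main results}
Both parts of Question \ref{question} have a positive answer, even for inequalities. In the following statements $P$ tends to infinity, and the implied constants depend on $F$ and $\ep$.

\begin{theorem}[Equal degrees]\label{equal}
There are integers $m(k)$ with
\[
m(k)\le 2k\log_2(2k)+1,\qquad m(k)\le(1+o(1))k\log_2k\quad(k\to\infty),
\]
such that every real additive system $F$ of $R$ forms of odd degree $k$ in $s>m(k)R$ variables satisfies
\[
N_F(P,\ep)\gg P^{s-m(k)R}\qquad\text{for all }\ep>0 .
\]
In particular $v_\Q(R,k)\le w(R,k)\le m(k)R$.
\end{theorem}

Together with \eqref{chain} and Example \ref{lower} this gives an asymptotic formula.

\begin{corollary}\label{sharp}
As $k\to\infty$ through the odd integers for which $2k+1$ is prime, each of
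\[
\max_p v_{\Q_p}(R,k),\qquad v_\Q(R,k),\qquad w(R,k)
\]
equals $(1+o(1))Rk\log_2k$, uniformly in $R\ge1$.
\end{corollary}

For forms of different degrees one could apply Theorem \ref{equal} to one degree at a time. The resulting bound is a product over the degrees, so it is exponential in their number. Our method avoids this loss.

\begin{theorem}[Different degrees]\label{mixed}
Let $m=4k^3+1$. Every real additive system $F$ of $R$ forms of odd degrees $\le k$ in $s>mR$ variables satisfies $N_F(P,\ep)\gg P^{s-mR}$ for all $\ep>0$. In particular, if $F$ has rational coefficients, then it has a non-zero integer zero.
\end{theorem}

\begin{remark}\leavevmode
\begin{enumerate}
\item If even degrees are allowed, no bound polynomial in $R$ and $k$ holds, even over $\Q_p$. See \cite{AK,LM}.
\item Theorem \ref{equal} is asymptotically sharp along the sequence of degrees in Corollary \ref{sharp}. We do not claim that it is sharp for every $k$, or that the factor $k^3$ in Theorem \ref{mixed} is optimal.
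\end{enumerate}
\end{remark}

\section{The main tool}

Let $\psi$ be an additive character of $\Q_p$ with kernel $\Z_p$. For a vector $\theta=(\theta_d)_{d\in\cK}$ over any field we write $\theta[x]=\sum_d\theta_dx^d$. For $\theta\in\Q_p^{\cK}$ and a probability measure $\mu$ on $\Z_p$ we put
\[
\hat\mu(\theta)=\int\psi(\theta[x])\,d\mu(x),\qquad \br{\theta}=\max\big(1,\max_d|\theta_d|_p\big).
\]
Both depend only on $\theta$ modulo $\Z_p^{\cK}$. Since the degrees are odd, $\hat\mu$ is real whenever $\mu$ is invariant under $x\mapsto-x$.

\begin{definition}\label{adm}
A number $\ell>0$ is \emph{$p$-admissible} for $\cK$ if there is a probability measure $\mu=\sum_{i\ge0}c_i\mu_i$, where $c_i>0$ and $\mu_i$ is the normalized Haar measure of a non-empty compact open subset of $\Z_p$, such that for all $\theta$
\begin{enumerate}
\item $\hat\mu(\theta)\ge0$,
\item $\sum_ic_i|\hat\mu_i(\theta)|\le2\br\theta^{-1/\ell}$.
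\end{enumerate}
It is \emph{admissible} if it is $p$-admissible for every prime $p$.
\end{definition}

Any number larger than a $p$-admissible number is again $p$-admissible.

\begin{theorem}[Positivity]\label{tool}\leavevmode
\begin{enumerate}
\item The number $2k\log_2(2k)$ is admissible for $\{k\}$.
\item For $\delta>0$ and $k\ge k_0(\delta)$, the number $(1+\delta)k\log_2k$ is admissible for $\{k\}$.
\item The number $6k^2$ is admissible for every $\cK$.
\end{enumerate}
\end{theorem}

\begin{remark}
Adding mass at the origin to make a measure positive definite is familiar from Delsarte's linear programming method and from the theory of van der Corput sets \cite{KM}. A single atom at $0$ would violate condition (2) of Definition \ref{adm}. We therefore spread the extra mass over all $p$-adic scales.
\end{remark}

We need two estimates for complete exponential sums.

\begin{fact}\label{subgroup}
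Let $H\subset\F_p^*$ be a subgroup and $b\in\F_p^*$.
\begin{enumerate}
\item \emph{(Gauss)} $|\sum_{h\in H}e(bh/p)|\le\sqrt p$.
\item \emph{(Bourgain--Glibichuk--Konyagin \cite{BGK})} For every $\delta>0$ there is $\beta>0$ such that $|\sum_{h\in H}e(bh/p)|\le|H|p^{-\beta}$ whenever $|H|\ge p^\delta$ and $p$ is large in terms of $\delta$.
\end{enumerate}
\end{fact}

\begin{fact}[Cochrane--Zheng \cite{CZ}]\label{hua}
If $f\in\Z[x]$ has degree $\le k$ and its reduction modulo $p$ is a non-constant polynomial, then for all $n\ge1$
\[
\Big|\sum_{x\bmod p^n}e(f(x)/p^n)\Big|\le5p^{n(1-1/k)}.
\]
\end{fact}

For $t\in\Q_p$ let $g(t)$ be the mean of $\psi(ty^k)$ over $y\in\Z_p^*$.

\begin{lemma}\label{geometric}
Suppose that $\gamma>0$ and $|g(t)|\le\gamma$ for all $t\notin\Z_p$. Then
\[
\ell=\frac{k\log p}{\log(1+1/\gamma)}
\]
is $p$-admissible for $\{k\}$. One may always take $\gamma=1$. If $p\nmid k$ one may take
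\[
\gamma=\max_{b\in\F_p^*}|H|^{-1}\Big|\sum_{h\in H}e(bh/p)\Big|,
\]
where $H$ is the group of $k$-th powers in $\F_p^*$.
\end{lemma}

\begin{proof}
Let $p^\tau$ be the largest power of $p$ dividing $k$, so that $\tau+1\le k$. The $k$-th power of a random unit is uniformly distributed in the group of $k$-th powers of units. This group contains $1+p^{\tau+1}\Z_p$; for $p=2$ this holds because $k$ is odd. It is thus a union of additive cosets of $p^{\tau+1}\Z_p$, and so
\begin{equation}\label{vanish}
g(t)=0\quad\text{if } |t|_p>p^{\tau+1}.
\end{equation}
In particular, if $p\nmid k$ only the values with $|t|_p=p$ have to be bounded. This proves the assertions about the choice of $\gamma$.

Put $\lambda=\gamma/(1+\gamma)$ and $c_i=(1-\lambda)\lambda^i$. Let $\mu_i$ be the normalized Haar measure of $p^i\Z_p^*$. Then $\hat\mu_i(\theta)=g(p^{ki}\theta)$, which is real. For $\theta\in\Z_p$ there is nothing to check. Otherwise let $n\ge1$ be minimal with $p^{kn}\theta\in\Z_p$, and consider the terms of $\sum_ic_i\hat\mu_i(\theta)$.

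For $i\ge n$ we have $\hat\mu_i(\theta)=1$, and these terms add up to $\lambda^n$. For $i\le n-2$ we have $|p^{ki}\theta|_p\ge p^{k+1}$, and the term vanishes by \eqref{vanish}. The term $i=n-1$ has absolute value at most $(1-\lambda)\lambda^{n-1}\gamma=\lambda^n$. Therefore
\[
\hat\mu(\theta)\ge0,\qquad\sum_ic_i|\hat\mu_i(\theta)|\le2\lambda^n .
\]
Finally $\lambda=p^{-k/\ell}$ and $p^{kn}\ge\br\theta$, so $\lambda^n\le\br\theta^{-1/\ell}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{tool}]
By Lemma \ref{geometric} with $\gamma=1$, the number $k\log_2p$ is $p$-admissible for $\{k\}$. For large $p$ we use that $|H|\ge(p-1)/k$.

\medskip
(1) We may assume that $p>4k^2$. By Fact \ref{subgroup}(1) we can take $\gamma=k\sqrt p/(p-1)$. Then $1+1/\gamma\ge\sqrt p/k>2$, and
\[
\frac{\log p}{\log(1+1/\gamma)}\le\frac{\log p}{\log(\sqrt p/k)}=2+\frac{2\log k}{\log(\sqrt p/k)}\le2\log_2(2k).
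\]

\medskip
(2) We may assume that $\delta<1$ and $p>k^{1+\delta}$. If $k$ is large, then so is $p$, and $|H|\ge(p-1)p^{-1/(1+\delta)}\ge p^{\delta/3}$. By Fact \ref{subgroup}(2) we can take $\gamma=p^{-\beta}$, with $\beta>0$ depending only on $\delta$. So $k/\beta$ is $p$-admissible, and $k/\beta\le k\log_2k$ for large $k$.

\medskip
(3) Put $\lambda=p^{-1/(6k)}$ and $c_i=(1-\lambda)\lambda^i$. This time let $\mu_i$ be the normalized Haar measure of $p^i\Z_p$. For $\theta\notin\Z_p^\cK$ let $n\ge1$ be minimal such that $p^{dn}\theta_d\in\Z_p$ for all $d$. The terms $c_i\hat\mu_i(\theta)$ with $i\ge n$ are again positive and add up to $\lambda^n$.

For $i<n$ the polynomial $\theta[p^ix]$ has a coefficient of absolute value $\ge p^{n-i}$. So $|\hat\mu_i(\theta)|\le5p^{-(n-i)/k}$ by Fact \ref{hua}, and
\[
\sum_{i<n}c_i|\hat\mu_i(\theta)|\le5(1-\lambda)\lambda^n\sum_{j\ge1}p^{-5j/(6k)}=5\lambda^n\,\frac{1-p^{-1/(6k)}}{p^{5/(6k)}-1}\le\lambda^n .
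\]
In the last step we used that $1-p^{-y}\le y\log p\le p^y-1$ for $y>0$. Since $\hat\mu$ is real, we get $\hat\mu(\theta)\ge0$. Since $p^{kn}\ge\br\theta$, we also get $\sum_ic_i|\hat\mu_i(\theta)|\le2\lambda^n\le2\br\theta^{-1/(6k^2)}$.
\end{proof}

\section{Positivity of $p$-adic densities}

We apply Theorem \ref{tool} to systems satisfying a rank condition of the kind used in \cite{LPW,BC}.

\begin{definition}
An additive system over $K$ is \emph{$m$-partitionable} if there are pairwise disjoint sets $J_{d,i}\subset\{1,\dots,s\}$, for $d\in\cK$ and $1\le i\le m$, such that each family $(a_{dj})_{j\in J_{d,i}}$ is a basis of $K^{R_d}$.
\end{definition}

For $\alpha=(\alpha_d)_{d\in\cK}$ with $\alpha_d\in K^{R_d}$ we put $\theta_j(\alpha)=(\alpha_d\cdot a_{dj})_{d\in\cK}$. Thus
\[
\alpha\cdot F(x)=\sum_{j=1}^s\theta_j(\alpha)[x_j].
\]
Partitionability will be used through the inequality
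\begin{equation}\label{amgm}
\prod_{i=1}^m\prod_{j\in J_{d,i}}y_j\le\sum_{i=1}^m\prod_{j\in J_{d,i}}y_j^m\qquad(y_j\ge0).
\end{equation}

\begin{theorem}\label{local}
Let $\ell$ be $p$-admissible for $\cK$ and let $m>\ell$ be an integer. Let $F$ be an additive system with coefficients in $\Z_p$ which is $m$-partitionable over $\Q_p$. Then
\[
\liminf_{n\to\infty}\ p^{nR}\operatorname{vol}\{x\in\Z_p^s:F(x)\equiv0\bmod p^n\}>0 .
\]
\end{theorem}

\begin{proof}
Let $\mu=\sum c_i\mu_i$ be as in Definition \ref{adm} and put $h(\theta)=\sum_ic_i|\hat\mu_i(\theta)|$. In the following sums $\alpha$ runs over $(\Q_p/\Z_p)^R$.

\begin{claim}\label{converge}
$\sum_\alpha\prod_{j=1}^sh(\theta_j(\alpha))<\infty$.
\end{claim}

\begin{proof}
For $t\in\Q_p$ write $\br t=\max(1,|t|_p)$. For $j\in J_{d,i}$ we bound $h(\theta_j(\alpha))$ by $2\br{\alpha_d\cdot a_{dj}}^{-1/\ell}$, and we bound the remaining factors by $1$. The resulting sum is a product over $d$. By \eqref{amgm} it suffices to show that
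\[
\sum_{\alpha_d}\prod_{j\in J_{d,i}}\br{\alpha_d\cdot a_{dj}}^{-m/\ell}<\infty
\]
for all $d$ and $i$. The endomorphism $\alpha_d\mapsto(\alpha_d\cdot a_{dj})_{j\in J_{d,i}}$ of $(\Q_p/\Z_p)^{R_d}$ has finite kernel. So this sum is at most a constant times
\[
\Big(\sum_{t\in\Q_p/\Z_p}\br t^{-m/\ell}\Big)^{R_d}\le\Big(\sum_{n\ge0}p^{n(1-m/\ell)}\Big)^{R_d},
\]
which is finite since $m>\ell$.
\end{proof}

For $\mathbf i=(i_1,\dots,i_s)$ put $c_{\mathbf i}=\prod_jc_{i_j}$, $\mu_{\mathbf i}=\mu_{i_1}\times\dots\times\mu_{i_s}$ and
\[
\sigma(\mathbf i)=\sum_\alpha\prod_{j=1}^s\hat\mu_{i_j}(\theta_j(\alpha)).
\]
This series converges absolutely by Claim \ref{converge}. Summing over the $\alpha$ with $p^n\alpha=0$ and using orthogonality of characters, we see that
\[
\sigma(\mathbf i)=\lim_{n\to\infty}p^{nR}\mu_{\mathbf i}\{x:F(x)\equiv0\bmod p^n\}.
\]
Claim \ref{converge} also allows us to interchange the sums over $\mathbf i$ and $\alpha$:
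\[
\sum_{\mathbf i}c_{\mathbf i}\sigma(\mathbf i)=\sum_\alpha\prod_{j=1}^s\hat\mu(\theta_j(\alpha))\ge1 .
\]
The inequality holds because all terms are non-negative and the term $\alpha=0$ equals $1$. Hence $\sigma(\mathbf i)>0$ for some $\mathbf i$. The theorem follows, since $\mu_{\mathbf i}$ is bounded by a constant multiple of the Haar measure.
\end{proof}

\section{Weyl sums}

Here we collect the known analytic results that we need. For $\theta\in\Q^\cK$ with common denominator $q$, and for $\beta\in\R^\cK$, we put
\[
S(\theta)=\frac1q\sum_{x\bmod q}e(\theta[x]),\qquad I(\beta)=\frac12\int_{-1}^1e(\beta[x])\,dx .
\]
Both numbers are real.

\begin{definition}\label{weyl}
A positive integer $u$ is a \emph{Weyl exponent} for $\cK$ if there are sets $\cA_P\subset[1,P]\cap\Z$ and a constant $c>0$ such that the sums
\[
\phi_P(\theta)=\frac1{2P}\sum_{|x|\in\cA_P}e(\theta[x]),\qquad\theta\in\R^\cK,
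\]
have the following properties for large $P$.
\begin{enumerate}
\item[(W1)] For each $d\in\cK$, the function $\phi^*_{P,d}(t)=\max\{|\phi_P(\theta)|:\theta_d=t\}$ satisfies $\int_0^1\phi_{P,d}^*(t)^u\,dt\ll P^{-d}$.
\item[(W2)] For each $\delta>0$ there is an integer $Q\ge1$ such that, for $P\ge P_0(\delta)$, the inequality $|\phi_P(\theta)|\ge\delta$ implies that each $\theta_d$ lies within $QP^{-d}$ of $Q^{-1}\Z$.
\item[(W3)] For each $\theta\in\Q^\cK$ we have $\phi_P\big((\theta_d+P^{-d}\beta_d)_d\big)\to cS(\theta)I(\beta)$ as $P\to\infty$, uniformly for bounded $\beta$.
\end{enumerate}
\end{definition}

\begin{proposition}\label{exponents}\leavevmode
\begin{enumerate}
\item Put $u(3)=10$ and $u(k)=\lceil k(\log k+4.20032)\rceil$ for $k\ge5$. Then $u(k)$ is a Weyl exponent for $\{k\}$.
\item The number $4k^3$ is a Weyl exponent for every $\cK$.
\end{enumerate}
\end{proposition}

The first part rests on estimates for smooth Weyl sums. They are collected in \cite[\S2.2 and \S3.2]{RY}.

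\begin{fact}\label{smooth}
Let $\eta>0$ be small in terms of $k$. Let $\cA_P$ be the set of integers in $[1,P]$ with no prime factor exceeding $P^\eta$, and let $f(t)=\sum_{x\in\cA_P}e(tx^k)$.
\begin{enumerate}
\item For $k\ge5$ we have $\int_0^1|f(t)|^{u(k)}dt\ll P^{u(k)-k}$.
\item If $\delta>0$ is fixed, $P$ is large and $|f(t)|\ge\delta P$, then there are integers $b$ and $q\ge1$ with $q+P^k|qt-b|\ll_\delta1$.
\item There is $c>0$ such that for each $t\in\Q$, uniformly for bounded $\beta$,
\[
P^{-1}f(t+P^{-k}\beta)\to cS(t)\int_0^1e(\beta x^k)\,dx .
\]
\end{enumerate}
\end{fact}

Part (1) is due to Br\"udern and Wooley \cite{BW}. Part (2) is obtained by applying Lemmas 3 and 4 of \cite{BC} in succession: the first bounds $q+P^k|qt-b|$ by a power of $\log P$, and the second then bounds it by a constant. Part (3) comes from \cite[Lemma 5.4]{Va89}.

For the second part we use ordinary Weyl sums.

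\begin{fact}\label{classical}
Let $f(\theta)=\sum_{1\le x\le P}e(\theta[x])$, where $P$ is large in terms of $k$.
\begin{enumerate}
\item \emph{(\cite[Theorem 1.6]{Wo})} If $|f(\theta)|>P^{1-1/(4k^2)}$, then there are integers $q$ and $b_d$ without a common factor such that $1\le q\le P^{1/(3k)}$ and $|q\theta_d-b_d|\le P^{1/(3k)-d}$ for all $d$.
\item \emph{(\cite[Theorems 7.1--7.3]{Va})} Let $q\ge1$ and the $b_d$ have no common factor, and let $\theta_d=b_d/q+P^{-d}\beta_d$. Then
\[
f(\theta)=PS(b/q)\int_0^1e(\beta[x])\,dx+O\big(q(1+|\beta|)\big).
\]
Moreover $S(b/q)\ll q^{-1/(2k)}$, and the integral is $\ll(1+|\beta|)^{-1/k}$.
\end{enumerate}
\end{fact}

\begin{proof}[Proof of Proposition \ref{exponents}]
In both cases $\phi_P=P^{-1}\operatorname{Re}f$, because the degrees are odd.

\medskip
(1) Everything follows from Fact \ref{smooth}, except (W1) for $k=3$. In that case $\int_0^1|f|^{10}$ is at most the number of solutions of $x_1^3+\dots+x_5^3=y_1^3+\dots+y_5^3$ in positive integers $\le P$. This number is $O(P^7)$ by the classical circle method \cite[Chapter 2]{Va}.

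\medskip
(2) We take $\cA_P=[1,P]\cap\Z$. Then (W3) holds with $c=1$ by Fact \ref{classical}(2). Suppose that $|\phi_P(\theta)|\ge\delta>P^{-1/(4k^2)}$, and choose $q$ and $b$ as in Fact \ref{classical}(1). The error term in Fact \ref{classical}(2) is $O(P^{1/(3k)})$, which is less than $\delta P/2$ for large $P$. Hence
\[
q\ll\delta^{-2k},\qquad|\beta|\ll\delta^{-k}.
\]
This proves (W2). It also shows that the set of $t\in[0,1]$ with $\phi^*_{P,d}(t)\ge\delta$ has measure $O(\delta^{-5k}P^{-d})$. Let $u=4k^3>5k$. Summing over dyadic values of $\delta$ we get
\[
\int_0^1\phi^*_{P,d}(t)^u\,dt\ll P^{-d}+P^{-u/(4k^2)}\ll P^{-d}.\qedhere
\]
\end{proof}

\section{Partitionable systems}

\begin{theorem}\label{partition}
Let $\ell$ be admissible for $\cK$, let $u$ be a Weyl exponent for $\cK$, and let $m>\max(\ell,u)$ be an integer. Then every real $m$-partitionable additive system $F$ satisfies $N_F(P,\ep)\gg P^{s-D}$ for all $\ep>0$.
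\end{theorem}

\begin{remark}
The proof is a version of the Davenport--Heilbronn method, in the spirit of \cite{BC,Fr}. The new point is that Theorem \ref{local} makes all local hypotheses unnecessary.
\end{remark}

\begin{proof}
We may assume that $R\ge1$. Let $A_d$ be the matrix with columns $a_{dj}$; it has rank $R_d$. Composing each $F_d$ with an invertible linear map does not affect the statement. So we may assume that the first $r_d$ rows of $A_d$ are integral and form a $\Q$-basis of the space of rational vectors in the real row space of $A_d$. These rows define an integral subsystem $F'$ of $r=\sum_dr_d$ forms. It is again $m$-partitionable, since the projection of a basis of $\R^{R_d}$ contains a basis of $\R^{r_d}$.

Let $\Lambda\cong\Q^r$ be the set of $\alpha\in\R^R$ whose coordinates corresponding to $F'$ are rational and whose other coordinates vanish. By construction,
\begin{equation}\label{rational}
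\theta_1(\alpha),\dots,\theta_s(\alpha)\in\Q^\cK\iff\alpha\in\Lambda .
\end{equation}

We may also assume that $\ep\le1$. Put
\[
W_1(t)=\ep\Big(\frac{\sin\pi\ep t}{\pi\ep t}\Big)^2,\qquad\Phi_P(\alpha)=\prod_{j=1}^s\phi_P(\theta_j(\alpha)),
\]
and let $W(\alpha)$ be the product of the values of $W_1$ at the $R$ coordinates of $\alpha$. The Fourier transform of $W_1$ is $\max(0,1-|y|/\ep)$. Therefore
\[
N_F(P,\ep)\ge(2P)^s\int_{\R^R}W\Phi_P ,
\]
and it suffices to show that $P^D\int W\Phi_P$ has a positive limit.

\subsection{The minor arcs}

\begin{claim}\label{cube}
For each index $j_0$, uniformly over all unit cubes $C\subset\R^R$ with sides parallel to the axes,
\[
\int_C\prod_{j\ne j_0}|\phi_P(\theta_j(\alpha))|\,d\alpha\ll P^{-D}.
\]
\end{claim}

\begin{proof}
Since $m>u$, after renumbering we may assume that $j_0\notin J_{d,i}$ for all $d$ and all $i\le u$. For $j\in J_{d,i}$ with $i\le u$ we bound the $j$-th factor by $\phi^*_{P,d}(\alpha_d\cdot a_{dj})$. We bound the other factors by $1$. The integral then splits into a product over $d$.

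Apply \eqref{amgm} with $u$ in place of $m$, and in the $i$-th summand take the numbers $\alpha_d\cdot a_{dj}$, $j\in J_{d,i}$, as new variables. They range over a set of bounded diameter. By periodicity and (W1), the factor belonging to $d$ is $O(P^{-dR_d})$.
\end{proof}

The suprema of $W$ over the unit cubes with integer vertices have a finite sum. Hence
\begin{equation}\label{bounded}
P^D\int_{\R^R}W|\Phi_P|\ll1 .
\end{equation}
For a finite set $\Lambda_0\subset\Lambda$ and $B>0$, let $\fM(\Lambda_0,B)$ be the union of the boxes
\[
\{\alpha:|\alpha_d-\xi_d|\le BP^{-d}\text{ for all }d\},\qquad\xi\in\Lambda_0 .
\]

\begin{claim}\label{tight}
For every $\rho>0$ there are $\Lambda_0$ and $B$ such that for all large $P$
\[
P^D\int_{\R^R\setminus\fM(\Lambda_0,B)}W|\Phi_P|\le\rho .
\]
\end{claim}

\begin{proof}
By Claim \ref{cube} we can choose $T$ so that the region $|\alpha|>T$ contributes at most $\rho/2$. By the same claim, the $\alpha$ with $|\phi_P(\theta_j(\alpha))|<\delta$ for some $j$ contribute $O(\delta)$. We fix $\delta$ so that this is at most $\rho/2$.

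Consider any remaining $\alpha$. By (W2), the vector $\alpha_dA_d\in\R^s$ lies within $QP^{-d}$ of a point $z_d\in Q^{-1}\Z^s$. As $|\alpha|\le T$, the point $z_d$ belongs to a finite set independent of $P$. The points of this set outside the row space of $A_d$ have positive distance from that space. So for large $P$ we have $z_d=\xi_dA_d$ for a unique $\xi_d$, and then $|\alpha_d-\xi_d|\ll QP^{-d}$. By \eqref{rational} the vector $\xi=(\xi_d)$ lies in $\Lambda$, and there are only finitely many possibilities for it.
\end{proof}

\subsection{The major arcs}
Put $\cS(\xi)=\prod_jS(\theta_j(\xi))$ and $\cI(\beta)=\prod_jI(\theta_j(\beta))$. Fix $\Lambda_0$ and $B$. For large $P$ the boxes forming $\fM(\Lambda_0,B)$ are disjoint. Substituting $\alpha_d=\xi_d+P^{-d}\beta_d$ and using (W3), we find that
\[
\lim_{P\to\infty}P^D\int_{\fM(\Lambda_0,B)}W\Phi_P=c^s\sum_{\xi\in\Lambda_0}W(\xi)\cS(\xi)\int_{|\beta|\le B}\cI(\beta)\,d\beta .
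\]
The same formula holds with $\Phi_P$, $\cS$, $\cI$ replaced by their absolute values. Since $W(0)>0$ and $\cS(0)=\cI(0)=1$, it follows from \eqref{bounded} that $\sum_{\Lambda}W|\cS|$ and $\int|\cI|$ are both finite.

Claim \ref{tight} remains true when $\Lambda_0$ and $B$ are enlarged. Moreover $\cS$ is periodic modulo $\Z^r$, we have $W_1(0)=\ep$, and $\sum_{n\in\Z}W_1(t+n)=1$ by Poisson summation. We conclude that
\[
\lim_{P\to\infty}P^D\int_{\R^R}W\Phi_P=c^s\ep^{R-r}\,\fS\,\fJ ,
\]
where
\[
\fS=\sum_{\xi\in(\Q/\Z)^r}\cS(\xi),\qquad\fJ=\int_{\R^R}\cI(\beta)\,d\beta
\]
converge absolutely.

\subsection{Positivity of the main term}
If $r=0$ then $\fS=1$. In general, the Chinese remainder theorem gives $\cS(\xi+\xi')=\cS(\xi)\cS(\xi')$ when $\xi$ and $\xi'$ have coprime orders. Thus $\fS$ is an absolutely convergent product $\prod_p\sigma_p$, where $\sigma_p$ is the sum over the $\xi$ of $p$-power order. By orthogonality,
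\[
\sigma_p=\lim_{n\to\infty}p^{nr}\operatorname{vol}\{x\in\Z_p^s:F'(x)\equiv0\bmod p^n\}.
\]
Every $\sigma_p$ is positive by Theorem \ref{local}. Hence $\fS>0$.

Let $\nu$ be the image under $F$ of the normalized Lebesgue measure on $[-1,1]^s$. Its Fourier transform $\cI$ is integrable. So $\nu$ has a continuous density, whose value at $0$ is $\fJ$.

The map $F$ is odd. By the Borsuk--Ulam theorem, the real algebraic cone $Z=F^{-1}(0)$ has a non-zero point in every linear subspace of dimension $R+1$. A cone of dimension $<s-R$ would meet a generic such subspace only at $0$, so $\dim Z\ge s-R$. Hence $Z\cap(-1,1)^s$ contains a smooth submanifold of dimension $s-R$. For small $t>0$ its $t$-neighbourhood in the cube has volume $\gg t^R$, and $|F|\ll t$ on this neighbourhood. Therefore $\nu\{y:|y|\le t\}\gg t^R$, and so $\fJ>0$.
\end{proof}

\section{Arbitrary systems}

It remains to remove the rank condition. As in \cite{LPW}, this is done with a theorem on matroids.

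\begin{fact}[Edmonds--Fulkerson \cite{EF}]\label{matroid}
Matroids on a finite set $J$, with rank functions $\rho_1,\dots,\rho_t$, have pairwise disjoint bases if and only if
\[
|J\setminus J'|\ge\sum_{i=1}^t\big(\rho_i(J)-\rho_i(J')\big)\qquad\text{for all }J'\subset J .
\]
\end{fact}

\begin{theorem}\label{general}
Let $\ell$ be admissible for $\cK$, let $u$ be a Weyl exponent for $\cK$, and let $m>\max(\ell,u,k)$ be an integer. Then every real additive system $F$ with degrees in $\cK$ and $s>mR$ satisfies $N_F(P,\ep)\gg P^{s-mR}$ for all $\ep>0$.
\end{theorem}

\begin{proof}
For $J\subset\{1,\dots,s\}$ let $V_d(J)$ be the span of the vectors $a_{dj}$, $j\in J$, and let $\rho_d(J)$ be its dimension. Choose $J$ to maximize
\[
\Delta(J)=|J|-m\sum_d\rho_d(J).
\]
Comparison with the full set gives $\Delta(J)\ge s-mR>0$. Comparison with a subset $J'\subset J$ gives
\[
|J\setminus J'|\ge m\sum_d\big(\rho_d(J)-\rho_d(J')\big).
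\]
Set $x_j=0$ for $j\notin J$, and identify $V_d(J)$ with $\R^{\rho_d(J)}$. We obtain an additive system in $|J|$ variables with $\rho_d(J)$ forms of degree $d$. It is $m$-partitionable, by Fact \ref{matroid} applied to $m$ copies of each $\rho_d$. Theorem \ref{partition} now yields
\[
N_F(P,\ep)\gg P^{|J|-\sum_dd\rho_d(J)}\ge P^{\Delta(J)}\ge P^{s-mR}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{equal}]
Let $m(k)$ be the least integer which exceeds both $u(k)$ and some number admissible for $\{k\}$. Since $u(k)>k$, Theorem \ref{general} and Proposition \ref{exponents}(1) give the required lower bound for $N_F(P,\ep)$.

We have $u(3)=10<6\log_26$. For $k\ge5$ we have $u(k)\le k(\log k+4.5)\le2k\log_2(2k)$. So $m(k)\le2k\log_2(2k)+1$ by Theorem \ref{tool}(1). Since $\log2<1$, we also have $u(k)\le k\log_2k$ for large $k$. So $m(k)\le(1+o(1))k\log_2k$ by Theorem \ref{tool}(2).
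\end{proof}

\begin{proof}[Proof of Theorem \ref{mixed}]
Take $\cK=\{1,3,\dots,k\}$. By Theorem \ref{tool}(3) and Proposition \ref{exponents}(2), Theorem \ref{general} applies with $\ell=6k^2$, $u=4k^3$ and $m=4k^3+1$.
\end{proof}

\end{document}
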